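\documentclass[a4paper,10pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newcommand{\para}[1]{\par\medskip\refstepcounter{subsection}\noindent
 \textsc{\thesubsection\ #1}\ ---\ }
\newcommand{\readme}{\noindent\textsc{Readme.}\ ---\ }
\newcommand{\step}[1]{\par\smallskip\emph{#1}\ }

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\fS}{\mathfrak{S}}
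\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\DA}{\mathrm{DA}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\title{On compatibility at all places\\ of the $\ell$-adic realisations of a motive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\para{Main result.}
We prove the following (theorem~\ref{main}).

\begin{quote}\itshape
Let $M$ be a motive in the sense of Andr\'e over a finitely generated field
$K\subset\CC$, and let $E\subset\End(M)$ be a field, with set of finite
places~$\Lambda$.

\textup{(a)} If $(M,E)$ is accessible, for instance if $M$ is abelian, then
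$\HH_\Lambda(M)$ is compatible above every prime number.

\textup{(b)} For arbitrary $(M,E)$, the system $\HH_\Lambda(M)$ is compatible
above all but finitely many prime numbers.
\end{quote}

Here $\HH_\Lambda(M)$ is the system of Galois representations
$\HH_\lambda(M)=\HH_\ell(M)\otimes_{E\otimes\QQ_\ell}E_\lambda$.
Commelin~\cite{Co} showed that for abelian~$M$ this system is
\emph{quasi-compatible}: at each closed point of a dense open subset of a model
of~$K$, the characteristic polynomials of some power of Frobenius agree. Our
theorem removes the power, includes the places of bad reduction, and goes
beyond abelian motives. Two terms in it need a definition.

\para{Compatibility above a prime.}
Let $v$ be a valuation of~$K$, of any rank, whose residue field is finite of
characteristic~$p$. A \emph{Weil element} at~$v$ is an element of a
decomposition group of~$v$ that induces an integral power of Frobenius. We call
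$\HH_\Lambda(M)$ \emph{compatible above~$p$} if for every such~$v$ and every
Weil element~$w$ at~$v$, the characteristic polynomial of~$w$ on
$\HH_\lambda(M)$ lies in $E[t]$ and is the same for all $\lambda\nmid p$.
Arbitrary ramification is allowed, and $K$ is not extended.

A regular closed point of a model of~$K$ is the centre of a valuation with the
same residue field. So (b) implies compatibility in the sense of Serre. Every
closed point is the centre of a valuation with finite residue field. So (a)
implies the \emph{strong} quasi-compatibility that \cite{Co} obtains for
abelian varieties and \textsc{cm}~motives.

\para{Accessible motives.}\label{access}
Consider classes in $\prod_\ell\HH^{2d}(X,\QQ_\ell(d))$, where $X$ runs through
the smooth projective varieties over an algebraically closed field of
characteristic~$0$. The \emph{accessible} classes form the smallest collection
that contains the algebraic classes and is stable under $\QQ$-linear
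combinations, external products, algebraic correspondences, and
\emph{parallel transport}. The last condition means: if $f$ is a smooth
projective family over a connected variety, then a global section of
$\prod_\ell\mathrm R^{2d}f_*\QQ_\ell(d)$ that is accessible at one point is
accessible at all points. The name is borrowed from Deligne's work on abelian
varieties, see~\cite{Mi22}. Accessible classes are motivated, by
th\'eor\`eme~0.5 of~\cite{An96}.

Let $M$ be a summand of $\HH^i(X)(m)$. We call $(M,E)$ \emph{accessible} if
every element of~$E$, extended by zero to a correspondence on~$X_\CC$, is
accessible. Direct sums of such pairs are also called accessible. Hodge classes
on abelian varieties are accessible (\cite{De82}, and \S6.3 of~\cite{An96}), so
abelian motives qualify, for every~$E$. But there is no restriction on~$X$. For
example, Fermat hypersurfaces are dominated by products of curves~\cite{KS}.
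Hence a Hodge class on a power of a smooth hypersurface is accessible if it
deforms, as a Hodge class, to the Fermat point.

\para{Related work.}
For abelian varieties, after a finite extension of the base field, Frobenius
classes in the Mumford--Tate group were studied by Noot~\cite{No} and
Laskar~\cite{La}. Kisin and Zhou \cite{KZa,KZb} proved that they are independent
of~$\ell$ at all places of semistable reduction of a number field. Their result
includes $\ell=p$ and the monodromy operator, and they leave the non-semistable
case open. At places of good reduction one can also use Milne's rationality
conjecture, now a theorem~\cite{OAI}; see \cite{Mi25,Mi26}. Ito and
Zou~\cite{IZ} treat hyperk\"ahler varieties, again after a finite extension.

For an arbitrary variety over a $p$-adic field, the closest earlier result is
that of T.~Saito~\cite{Sa}, which extends work of Ochiai~\cite{Oc}: the
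alternating trace of a Weil element composed with an \emph{algebraic}
correspondence is independent of~$\ell$. We show that, for correspondences
commuting with the Weil element, this survives parallel transport. In
particular, each single $\HH^i_\ell(X)$ is independent of~$\ell$ as soon as $X$
deforms to a variety with good reduction (corollary~\ref{varieties}). To pass
from $p$-adic fields to general valuations we use a theorem of Lu and
Zheng~\cite{LZ}.

\para{What remains open.}
One expects the conclusion of (a) for every motive. We do not prove this: for a
motive that is not known to be accessible, finitely many residue
characteristics are left. We also say nothing about $\lambda\mid p$, and we do
not compare monodromy operators.

\para{Organisation of the paper.}
Section~\ref{numbers} is about motivated classes over~$\bar\FF_p$.
Section~\ref{curves} shows that certain projectors attached to a family over a
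curve are motivated. Section~\ref{spec} introduces specialisable classes and
deforms them in characteristic~$p$. Section~\ref{deform} deforms them in
characteristic~$0$ and proves the main result.

\para{Outline of the proof.}
As in~\cite{Co}, we deform the problem to a fibre where it is easy. We use no
Shimura varieties. Instead we look for a property of cohomology classes that
implies compatibility and is preserved by deformation. Roughly, a class is
\emph{specialisable} if on the first page of the weight spectral sequence it is
represented by one motivated cocycle, the same for the various~$\ell$.

Traces of motivated correspondences over~$\bar\FF_p$ lie in a subring~$R$ of
$\prod_{\ell\ne p}\QQ_\ell$. By computing discriminants of hard Lefschetz forms
we prove that $R$ is a domain in which $\QQ$ is algebraically closed. Hence
specialisable projectors cut out compatible systems.

To move a class along a $p$-adic curve, we move it along the components of the
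special fibre of a semistable model and across the nodes. The difficulty is
that a motivated map which is bijective on cohomology need not have a motivated
inverse. Each inverse that we need is constructed from the decomposition
theorem.

\para{Terminology and notation.}
We fix a prime~$p$ and put $\FF=\bar\FF_p$. From now on $\ell\neq p$. We
trivialise $\QQ_\ell(1)$, so that a Tate twist only shifts weights. We write
$h(X)$ for the cohomological motive of~$X$. A morphism $f$ is \emph{split} if
$fhf=f$ for some morphism~$h$.

A graded space~$A$ with an operator~$L$ of degree~$2$ is \emph{Lefschetz of
centre~$c$} if $L^i\colon A^{c-i}\to A^{c+i}$ is bijective for all $i\geq0$.
Then $L$ is part of an $\slt$-triple, with opposite operator~$L^\dagger$. A
graded $L$-linear map from centre~$c$ to centre~$c'$ is $\slt$-linear if
$c'=c$, and zero if $c'>c$. We use the same language for operators~$N$ that
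lower a weight by~$2$.

\section{Motivated numbers}\label{numbers}

\readme
All varieties in this section are smooth and projective over~$\FF$. The key
result is theorem~\ref{density}. Later sections only use the definitions,
corollary~\ref{algebraic} and lemma~\ref{fitting}.

\para{}
Put $\BB=\prod_\ell\QQ_\ell$ and $\HH(X)=\prod_\ell\HH^*(X,\QQ_\ell)$. We use
the hard Lefschetz theorem~\cite{De80} and the results of Katz and
Messing~\cite{KM}: K\"unneth projectors are algebraic, and the characteristic
polynomial of an algebraic correspondence on $\HH^i_\ell(X)$ is rational and
independent of~$\ell$.

Following \cite{An96,An06}, but taking all~$\ell$ together, the
\emph{motivated} classes are those obtained from the algebraic classes and the
correspondences
\[
 (L^{n-j})^{-1}\colon\HH^{2n-j}(X)\to\HH^j(X)\qquad(n=\dim X,\ L\text{ ample})
\]
by $\QQ$-linear combinations, external products and algebraic correspondences.
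Composites, transposes and traces of motivated correspondences are motivated.
So are $L^\dagger$ and the projectors onto the primitive parts $P^j(X)$. Let
$R\subset\BB$ be the ring of motivated classes on a point.

\begin{proposition}\label{disc}
Let $X$ be connected of dimension~$n$, let $k\le n$ be even, and let
$L_1,\dots,L_{n-k}$ be ample $\QQ$-divisors. The determinant of the form
$\int uvL_1\cdots L_{n-k}$ on $\HH^k(X)$ lies in $\QQ^\times\cdot(\BB^\times)^2$.
\end{proposition}

\begin{proof}
Call a form \emph{rational} if its determinant lies in this group. We use
induction on~$k$, the case $k=0$ being clear.

\step{Reductions.}
If $n=k$, then $\HH^k(X\times\PP^1)$ with the class $L+\mathrm{pt}$ is the
orthogonal sum of $\HH^k(X)$ and of $\HH^{k-2}(X)$ with the form
$-\int uvL^2$. If $n>k+1$, we cut by hypersurfaces and use weak Lefschetz. So
assume $n=k+1$, and write $L=L_1$. Blowing up a point adds a rational summand
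of rank~$1$, so assume that $b_k(X)$ is even. Replace $L$ by a large multiple.
For smooth $Y\in|2L|$ we have $\HH^k(Y)=\HH^k(X)\perp V$, where $V$ is the
vanishing cohomology. The isometry classes do not depend on~$Y$. We show that
$V$ and $\HH^k(Y)$ are rational.

\step{The space $V$.}
The Euler characteristic of~$Y$ is even, because the class of~$Y$ is divisible
by~$2$. Hence $V$ has even rank. Fix one prime~$\ell$. As $L$ is large, the
geometric monodromy is Zariski dense in $\mathrm O(V_\ell)$; see \S4.2 and \S4.4
of~\cite{De80}, and~\cite{Ka}. So some monodromy element has no
eigenvalue~$\pm1$. By Chebotarev's theorem there is a~$Y$ over a finite field
whose Frobenius~$g$ on $V_\ell(k/2)$ has no eigenvalue~$\pm1$. The
characteristic polynomial of~$g$ on $V(k/2)$ has coefficients in~$\QQ$, so
$\det(g-g^{-1})\in\QQ^\times$. The form $\langle(g-g^{-1})u,v\rangle$ is
alternating, so its determinant $\det(g-g^{-1})\det(V)$ is a square.

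\step{The space $\HH^k(Y)$.}
Take general $Y_1,Y_2\in|L|$, and put $D=Y_1\cap Y_2$ and $T=D\cap Y$. Consider
the pencil spanned by $Y$ and $Y_1+Y_2$, and blow up~$Y_1$ in its total space.
This gives a semistable degeneration with special fibre $Y_1'\cup_DY_2$, where
$Y_1'$ is the blow-up of $Y_1$ along~$T$. Let $J$ be the kernel of the
difference of restrictions $\HH^k(Y_1')\oplus\HH^k(Y_2)\to\HH^k(D)$. Then
$J^\perp$ is the image of the Gysin map, and $J^\perp\subset J$. The weight
spectral sequence \cite{RZ,Sa} identifies $J/J^\perp$ isometrically with
$W_k/W_{k-1}$ in the $\HH^k$ of the generic fibre, where $W_k=W_{k-1}^\perp$.
So for every~$\ell$ the space $\HH^k_\ell(Y)$ is Witt equivalent to
\[
 \HH^k_\ell(Y_1)\perp\HH^k_\ell(Y_2)\perp-\HH^{k-2}_\ell(T),
\]
and the difference of the ranks is independent of~$\ell$. The first two
summands are isometric, and the third is rational by induction.
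\end{proof}

The use of a general Frobenius on~$V$ is modelled on \S4.5 of~\cite{De80}.
Local invariants of intersection forms in characteristic~$p$ are also exploited
in \cite{Anc} and~\cite{Sig}.

\para{}
Let $(X,L)$ be connected and polarised, of dimension~$n$. Let $a\in P^k(X)$,
with $k$ even. Put $a^\flat=L^{n-k}a$, and assume that
$\langle a,a^\flat\rangle\in\BB^\times$. If the class
\[
 \theta=\langle a,a^\flat\rangle^{-1}\,a^\flat\otimes a^\flat\in\HH(X\times X)
\]
is algebraic, we call it a \emph{denominator}. The external product of two
denominators is a non-zero rational multiple of the denominator attached
to $a_1\otimes a_2$.

\begin{lemma}\label{denom}
For every motivated class~$\xi$ there is a denominator~$\theta$, with $k>0$,
such that $\xi\otimes\theta$ is algebraic.
\end{lemma}

\begin{proof}
The classes with this property are stable under the three operations. Given
$(X_0,L)$ of dimension~$n_0$, let $c_i$ be the algebraic correspondence
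$L^{n_0-i}\colon\HH^i\to\HH^{2n_0-i}$. We construct a denominator
for~$c_j^{-1}$. Put
\[
 U=\HH^j\oplus\HH^{j-2}\oplus\cdots,\qquad
 U'=\HH^{2n_0-j}\oplus\HH^{2n_0-j+2}\oplus\cdots,
\]
and let $b$ be their rank. Take $X=X_0^b$, and let $a$ generate
$\bigwedge^bU\subset\HH(X)$. Its degree~$k$ is even, as odd Betti numbers are
even. It is primitive, as $L^\dagger$ is nilpotent on~$U$. On~$a$, the Weyl
element of $\mathrm{SL}_2$ acts as a rational multiple of~$L^{n-k}$. On each
Lefschetz component of $\HH^i(X_0)$ it acts as a rational multiple of~$c_i$.
Therefore $L^{n-k}$ maps $\bigwedge^bU$ onto its dual $\bigwedge^bU'$, by a
rational multiple of $\det c_j\otimes\det c_{j-2}\otimes\cdots$. So $\theta$ is
a rational multiple of the antisymmetrisation of this algebraic class. By
Cramer's rule $c_j^{-1}\otimes\det c_j$ is the image of
$\bigwedge^{b_j-1}c_j$ under an algebraic correspondence. Hence
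$c_j^{-1}\otimes\theta$ is algebraic. To get $k>0$, multiply by the denominator
obtained from an elliptic curve and $j=1$.
\end{proof}

\begin{proposition}\label{squares}
For every $t\in R$ there is a non-empty open real interval such that
$1+\epsilon t\in\QQ^\times\cdot(\BB^\times)^2$ for all rational~$\epsilon$ in it.
\end{proposition}

\begin{proof}
Choose a denominator~$\theta$, attached to $(X,L,a)$ with $k>0$, such that
$t\theta$ is algebraic. Put $Y=X^5$, with the product polarisation~$L$, and put
$d=5n-k$. Fix a point of~$X$, and let $\iota_{ij}\colon X^2\to Y$ be the
corresponding inclusion of the factors $i$ and~$j$. Put
$z=\sum_{i<j}\iota_{ij*}\theta\in\HH^{2d}(Y)$. Then $Lz=0$ and $z^2=0$, and
$tz$ is algebraic. Define $\phi\in\End(P^k(Y))$ by $L^d\phi(u)=zu$.

\step{The operator $\phi$.}
Every multiple of~$a^\flat$ in the ring $\HH(X)$ is killed by~$L$. So the image
of~$\phi$ lies in
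\[
 \bigoplus_iP^k(X_i)\ \oplus\ \bigoplus_{i<j}P_{ij},\qquad
 P_{ij}=\bigoplus_{0<r<k}P^r(X_i)\otimes P^{k-r}(X_j),
\]
where $X_i$ is the $i$-th factor. On $P_{ij}$ only the term $\iota_{ij*}\theta$
acts, and $\phi$ preserves~$P_{ij}$. These ten blocks are permuted by the
symmetric group, which commutes with~$\phi$. For $u\in P^k(X_i)$ we have
\[
 \phi(u)=c\,\frac{\langle u,a^\flat\rangle}{\langle a,a^\flat\rangle}
 \sum_{j\neq i}a_j,\qquad c\in\QQ_{>0}.
\]
So the non-zero eigenvalues on $\bigoplus_iP^k(X_i)$ are $4c$, once, and $-c$,
four times. Consequently $\det(1+T\phi)=(1+4cT)f(T)^2$ with $f\in\BB[T]$.

\step{A projective bundle.}
Some multiple $\nu_0tz$, with $\nu_0\ge1$, is the Chern character of a class in
$K_0(Y)$. Write this class as the difference of a vector bundle and a sum of
copies of a negative power of~$L$, and twist by the inverse of that power.
Since $Lz=0$, we get a vector bundle~$\mathcal G$ with Chern character
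$m+\nu_0tz$. Adding a trivial bundle, we assume $m>k$. The total Segre class
of~$\mathcal G$ is $1+\nu tz$, with $\nu\in\QQ^\times$. We have
$\HH^k(\PP(\mathcal G))=\bigoplus_i\HH^{k-2i}(Y)\xi^i$, where $\xi$ is the
tautological class.

Take large rational numbers $x_1,\dots,x_{m-1+d}$, with elementary symmetric
functions~$\sigma_r$. The form given by the ample classes $\xi+x_rL$ is
\[
 (u\xi^i,v\xi^j)\mapsto
 \sigma_{d+i+j}\int uvL^{d+i+j}+\nu t\,\sigma_{i+j}\int uvL^{i+j}z.
\]
The subspace $P^k(Y)$ is orthogonal to
$L\HH^{k-2}(Y)\oplus\bigoplus_{i>0}\HH^{k-2i}(Y)\xi^i$, and on the latter the
second term vanishes. So the determinant of the form, divided by the
determinant obtained for the trivial bundle of rank~$m$, is
$\det(1+\nu t\phi/\sigma_d)$. By proposition~\ref{disc} we may therefore take
$\epsilon=4c\nu/\sigma_d$. As $\sigma_d$ takes all large rational values, we
are done.
\end{proof}

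\begin{theorem}\label{density}
If $t\in R$ is non-zero, then $t_\ell\neq0$ for a set of primes~$\ell$ of
density~$1$. In particular $R$ is a domain.
\end{theorem}

\begin{proof}
Let $\Sigma=\{\ell\mid t_\ell\ne0\}$. By proposition~\ref{squares} and weak
approximation, there are rational numbers that are squares at all
$\ell\notin\Sigma$ and have prescribed square classes at finitely many primes
of~$\Sigma$. In particular one of them is not a square, so $\Sigma$ is
infinite. Hence for every~$j$ we find $j$ such numbers that are independent
modulo squares. The complement of~$\Sigma$ then has upper density at
most~$2^{-j}$.
\end{proof}

\para{}\label{most}
Fix two primes $\ell_1,\ell_2$, the ones that we wish to compare. A statement
holds for \emph{most}~$\ell$ if it holds on a set of density~$1$ that contains
$\ell_1$ and~$\ell_2$. Let $Q$ be the localisation of~$R$ at the elements that
vanish at neither $\ell_1$ nor~$\ell_2$. Let $\MM$ be the pseudo-abelian rigid
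tensor category of motives over~$\FF$ whose morphisms are the motivated
correspondences tensored with~$Q$. Its objects are graded by weight. By
theorem~\ref{density}, a morphism in~$\MM$ has an $\ell$-adic realisation for
most~$\ell$, and these realisations determine it. From now on
\emph{motivated} refers to~$\MM$, and identities are meant for most~$\ell$.

\begin{corollary}\label{algebraic}
An element of~$Q$ that is algebraic over~$\QQ$ lies in~$\QQ$.
\end{corollary}

\begin{proof}
Since $Q$ is a domain, the minimal polynomial is irreducible. It has a root
in~$\QQ_\ell$ for most~$\ell$, so it is linear by Chebotarev's theorem.
\end{proof}

\begin{lemma}\label{fitting}
Let $f\colon A\to A'$ and $g\colon A'\to A$ be motivated. Assume that
$\rk f_\ell\le r$ for most~$\ell$, and that $(gf)_\ell$ has $r$ non-zero
eigenvalues for $\ell=\ell_1,\ell_2$. Then $fhf=f$, with $h=P(gf)g$ for some
$P\in Q[T]$.
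\end{lemma}

\begin{proof}
The trace of $\bigwedge^r(gf)$ is a unit of~$Q$. So for most~$\ell$ the kernel
of $gf$ equals that of~$f$ and is complementary to the image of~$gf$. By
Cayley--Hamilton the projector onto this image has the form $P(gf)gf$.
\end{proof}

\section{Families over a curve}\label{curves}

\readme
We construct the motivated maps that section~\ref{spec} needs. Over~$\CC$,
results of this kind follow from semisimplicity~\cite{dCM} or from the
Hodge--Riemann relations \cite{GN,BGS}. Here the relative hard Lefschetz
theorem takes their place.

\para{}\label{family}
Let $C$ be a smooth projective connected curve over~$\FF$. Let
$f\colon Z\to C$ be a \emph{semistable family}: $Z$ is smooth and projective,
and the fibres are connected reduced divisors of dimension~$n$ with strict
normal crossings. Fix an ample class~$L$ on~$Z$ and a smooth fibre
$i\colon Z_t\to Z$. We use the decomposition theorem and the relative hard
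Lefschetz theorem for~$f$, see~\cite{BBD}.

Monodromy acts semisimply on $\HH_\ell(Z_t)$. Let $\Pi$ be the projector onto
the invariants. We have $\im\Pi=\im i^*$ and $\ker\Pi=\ker i_*$. In each degree
the rank of~$\Pi$ is independent of~$\ell$, because it can be read off from the
poles of the $L$-function of the pure sheaf $\mathrm R^jf_*\QQ_\ell$ on the
smooth locus.

\begin{proposition}\label{fixed}
There is a motivated map $g\colon\HH(Z_t)\to\HH(Z)$ with $i^*g=\Pi$. By
transposition ${}^tg\,i_*=\Pi$, so $i_*$ is split.
\end{proposition}

\begin{proof}
By $L$-linearity it suffices to define $g$ on $P^j(Z_t)$, for $j\leq n$. Put
$g_0=(L^{n+1-j})^{-1}i_*L^{n-j}$. Since $i^*i_*=0$, the map $\phi=i^*g_0$ takes
values in the primitive invariants. It kills $\ker\Pi$. We claim that it is
injective on the primitive invariants. Then lemma~\ref{fitting} inverts it
there, and $g=g_0\phi^{-1}$ will do.

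Let $a$ be a primitive invariant such that $b=g_0a$ satisfies $i^*b=0$. The
perverse Leray filtration on $\HH^j(Z)$ is
$\im i_*\subset\ker i^*\subset\HH^j(Z)$. Its middle quotient is the
$\HH^0$ of ${}^p\mathcal H^{j-n-1}\mathrm Rf_*\QQ_\ell[n+1]$. By relative hard
Lefschetz, $L^{n+1-j}$ is injective on middle quotients. As
$L^{n+1-j}b\in\im i_*$, we get $b=i_*u$ with $u$ invariant. Then
$L^{n-j}(a-Lu)=0$, so $a=Lu$, and $a=0$ because $a$ is primitive.
\end{proof}

\para{}\label{page}
Fix $x\in C$. Let $Y$ be the disjoint union of the components of~$Z_x$, and let
$G\colon\HH(Y)\to\HH(Z)$ be the Gysin map. Let $\psi$ be the perverse sheaf of
nearby cycles of $\QQ_\ell[n]$, with the filtration defined by the monodromy
operator~$N$. The first page of the weight spectral sequence is
\[
 A=\HH^*(Z_x,\gr\psi),
\]
graded by hypercohomological degree. We recall from \cite{RZ} and \S2
of~\cite{Sa} that $A$ is a sum of cohomology groups of strata of~$Z_x$. The
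differential~$d$ and the operators $N$, $N^\dagger$, $L$ are algebraic
correspondences that do not depend on~$\ell$. The operator~$L$ commutes with
the others, and makes $A$ Lefschetz of centre~$0$.

Write $\slt$ for the algebra generated by $N$ and~$N^\dagger$. Then
$A^{\slt}=\HH(Y)$. The differential has $\slt$-weight~$-1$ and commutes
with~$N$. So $d$ and $d'=[N^\dagger,d]$ span a standard representation, and
$d^2=0$ gives $d'^2=0=dd'+d'd$. The operator
\[
 \delta=dd'=dN^\dagger d
\]
commutes with~$\slt$. On $\HH(Y)$ it is, up to sign, restriction to the double
locus followed by the Gysin map, which is $\pm{}^tGG$. Finally, $\HH(A,d)$ is
the weight-graded cohomology of the geometric generic fibre. It is Lefschetz
for~$L$, and also for~$N$ by 1.8.4 of~\cite{De80}.

\begin{proposition}\label{delta}
There is a motivated~$h$, commuting with~$\slt$, such that
$\delta h\delta=\delta$. Moreover $d$ and $d'$ map $\ker\delta$ into
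$\im\delta$, and $(\ker d\cap\ker d')/\im\delta\cong\HH(A,d)$.
\end{proposition}

\begin{proof}
Work with one~$\ell$ at a time.

\step{Step 1: the module structure.}
View $A$ as an $\slt$-equivariant graded module over the exterior algebra on
$d,d'$. Free modules are injective, so $A$ is the sum of a free module and a
module~$A'$ on which $\delta=0$. Write $A'=T\oplus T'$, where $T'=dA'+d'A'$ and
$T$ is $\slt$-stable. Then $\ker(d|_T)$ and $T'/dT$ are summands of $\HH(A,d)$,
so they are Lefschetz for~$N$. Hence $\ker(d|_T)$ and $dT$ are $\slt$-stable.
The bijection $T/\ker d\to dT$ between $\slt$-modules lowers all weights
by~$1$, so both sides vanish. Thus $d=d'=0$ on~$A'$.

This proves the last two assertions. It also gives an $L$-linear exact sequence
\begin{equation}\tag{$*$}
 0\to\HH(A,d)\to\ker\delta/\im\delta\xrightarrow{(d,d')}(\im\delta)^2\to0,
\end{equation}
and it shows that $4\rk\delta=\dim A-\dim\HH(A,d)$ is independent of~$\ell$.

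\step{Step 2: $\im\delta$ is Lefschetz of centre~$1$.}
Let $\mathcal E$ be the $\HH^1$ of an elliptic curve over an open subset of~$C$
with multiplicative reduction at~$x$. Let $\mathcal F$ be the intermediate
extension to~$Z$ of $f^*\Sym^m\mathcal E[n+1]$. Its nearby cycles are
$\psi_m=\psi\otimes\Sym^m\mathcal E_{\bar\eta}$. Their first page is
$A\otimes\Sym^m(\QQ_\ell^2)$, with differential $d\otimes1$. The $*$- and
$!$-restrictions of~$\mathcal F$ to~$Z_x$ are $(\ker N)[1]$ and
$(\coker N)[-1]$. The natural map from the second to the first is the class of
\[
 0\to\ker N\to\psi_m\xrightarrow{N}\psi_m\to\coker N\to0.
\]
By the decomposition theorem, the image of
$\HH^{a-1}(\coker N)\to\HH^{a+1}(\ker N)$ is the part of
${}^p\mathcal H^a\mathrm Rf_*\mathcal F$ supported at~$x$. These images are
pure, and together they form a Lefschetz module of centre~$1$.

Let $P_r$ be the primitive part of $\gr_r\psi_m$. Then $P_0$ is the lowest
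weight subobject of $\coker N$ and the highest weight quotient of $\ker N$. By
purity, the image above is isomorphic to the image of the induced map
$\HH^{a-1}(P_0)\to\HH^{a+1}(P_0)$. Pulling back and pushing out the extension
along~$P_0$ gives the composite of two extensions. The first is the extension
of $P_0$ by $NP_1$ that is a quotient of $\ker N$. The second is the extension
of $P_1$ by $P_0$ that is a quotient of $\ker N^2$. So the induced map is
$\pm dN^\dagger d$ on $\HH(P_0)=(A\otimes\Sym^m)^{\slt}$. Thus
$(\im\delta\otimes\Sym^m)^{\slt}$ is Lefschetz of centre~$1$ for every~$m$,
which proves the claim.

\step{Step 3: $\delta L^\dagger$ is injective on $S=\im\delta$.}
Put $J=\ker\delta$. By step~2 and~$(*)$, the spaces $S$, $J/S$ and $A/J$ are
Lefschetz of centres $1$, $0$ and~$-1$. Let $\iota\colon S\to A$ be the
inclusion, and put $\iota'=L^\dagger_A\iota-\iota L^\dagger_S$. For the triple
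of~$L$ acting on $\Hom(S,A)$, the map $\iota$ is a highest weight vector of
weight~$1$. So $[L,\iota']=\iota$.

It follows that $\iota'$ induces an $L$-linear map $S\to A/J$ of degree~$-2$.
Its kernel~$S_1$ is the kernel of $\delta L^\dagger$ on~$S$, and is Lefschetz
of centre~$1$. Next, $\iota'$ induces an $L$-linear map $S_1\to J/S$ of
degree~$-2$. After regrading it goes from centre~$-1$ to centre~$0$, so it
vanishes. Hence $\iota'\in\Hom(S_1,S)$, and the inclusion $S_1\to S$ lies in
the image of $\ad L$. But this inclusion is invariant under the triple of~$L$.
So $S_1=0$.

Now lemma~\ref{fitting}, with $f=\delta$ and $g=L^\dagger$, gives~$h$.
\end{proof}

\begin{corollary}\label{vertical}
\textup{(i)} Let $U\subset C\setminus\{t\}$ be a dense open subset. A motivated
class on~$Z$ that vanishes on~$Z_U$ is a sum of Gysin images of motivated
classes on components of the fibres over $C\setminus U$.

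\textup{(ii)} Let $J_x=\HH(Y)\cap\ker d$ be the space of classes on~$Y$ that
agree on the double locus. There is a motivated projector~$\varpi$ of $\HH(Y)$
onto~$J_x$ with $\varpi(J_x^\perp)\subset\im\delta$.
\end{corollary}

\begin{proof}
(i) For weight reasons, the class lies $\ell$-adically in
$\sum_{x\notin U}\im G_x$. Each ${}^tG_xG_x$ is split. So after subtracting
Gysin images of motivated classes, we may assume that the class is killed by
all~${}^tG_x$. By the decomposition theorem, $\sum\im G_x$ is the direct sum of
$\im i_*$ and the summands supported at points of $C\setminus U$. The maps
${}^tG_x$ kill the former and are jointly injective on the latter. So the class
lies in $\im i_*$, and $i_*$ is split.

(ii) Put $\varpi=(1-d'hd+dhd')(1-h\delta)$. It commutes with~$\slt$. By
proposition~\ref{delta} it is a projector of~$A$ onto $\ker d\cap\ker d'$. So
it restricts to a projector of $\HH(Y)$ onto~$J_x$. The space $J_x^\perp$ is the
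Gysin image of the double locus, so it lies in $\im d+\im d'$. Finally
$\varpi d=d(1-h\delta)$ and $\varpi d'=d'(1-h\delta)$ have image in~$\im\delta$.
\end{proof}

\section{Specialisable classes}\label{spec}

\readme
We define specialisable classes and show that they have rational traces
(lemma~\ref{traces}). We then move them along a curve in characteristic~$p$
(proposition~\ref{transportp}).

\para{}\label{formalism}
We use the $\infty$-categories $\DA$ of \'etale motives with rational
coefficients, and their constructible parts~$\DA_c$. We need the following
facts.

\emph{Weight complexes} \cite{Bo,Ao}. Over a perfect field, every
$M\in\DA_c$ has a finite decreasing filtration with graded pieces $P^i[-i]$,
where the $P^i$ are Chow motives. The complex $P^\bullet$ defines an exact
symmetric monoidal functor of $\infty$-categories. In particular we get
\[
 r\colon\DA_c(\FF)\to K^b(\MM).
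\]
The $\ell$-adic cohomology of $r(M)$ is $\gr^W\HH_\ell(M)$. The part of
weight~$w$ in position~$a$ of the complex contributes to degree $a+w$.

\emph{Nearby cycles} (\S10 and \S11 of~\cite{Ay}; see also \cite{BGV}). Schemes
over a discrete valuation ring have a lax monoidal nearby cycle
functor~$\Psi$. It receives a map from $i^*j_*$ and carries a monodromy
operator $N\colon\Psi\to\Psi(-1)$. All this is compatible with $\ell$-adic
realisation. On constructible motives over the fraction field itself, $\Psi$ is
symmetric monoidal and insensitive to finite extensions.

Let $k$ be $\bar\QQ_p$, or an algebraic closure of $\FF(C)$ with a place above
a point $x\in C$. We obtain a symmetric monoidal functor
\[
 \Phi=r\circ\Psi\colon\DA_c(k)\to K^b(\MM),
\]
written $\Phi_x$ in the second case. The $\ell$-adic cohomology of $\Phi(M)$ is
$\gr^W\HH_\ell(M)$, where $W$ is the filtration by Frobenius weights at the
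given place.

A \emph{Tate class} of~$M$ is an element $\gamma\in\prod_\ell\HH^0_\ell(M)$ such
that each $\gamma_\ell$ is Galois invariant over some $p$-adic field,
respectively some function field over a finite field. It lies in $W_0$, and
$N\gamma=0$.

\begin{definition}
A Tate class is \emph{specialisable} if its image in $\gr^W_0\HH^0_\ell(M)$ is,
for most~$\ell$, the realisation of one morphism $\one\to\Phi(M)$ in
$K^b(\MM)$.
\end{definition}

For a variety~$X$ we apply this to $M=h(X)(d)[2d]$.

\begin{lemma}\label{traces}
Let $k=\bar\QQ_p$.

\textup{(i)} Algebraic classes are specialisable. Specialisable classes are
stable under $\QQ$-linear combinations, external products and algebraic
correspondences.

\textup{(ii)} If a polarised variety has good reduction, then its K\"unneth
projectors and the operators $(L^{n-j})^{-1}$ are specialisable.

\textup{(iii)} Let $X$ be smooth and projective over a finite extension~$F$
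of~$\QQ_p$, and let $w$ be a Weil element of~$F$. Let $u$ be a specialisable
correspondence on~$X$ that commutes with~$w$ and is algebraic over~$\QQ$ as an
endomorphism. Then $\sum_i(-1)^i\tr(uw\mid\HH^i_\ell(X))$ is the same rational
number for $\ell=\ell_1,\ell_2$.
\end{lemma}

\begin{proof}
Part (i) holds because $\Phi$ is a monoidal functor. Part (ii) holds because
$\Psi h(X)$ is the motive of the reduction.

In (iii), the element~$w$ acts on $\Psi h(X)$ semilinearly with respect to a
power of the Frobenius of~$\FF$. Composing with the relative Frobenius gives an
automorphism of $\Psi h(X)$ in $\DA_c(\FF)$ that induces~$w$ on
$\gr^W\HH_\ell(X)$; compare \cite{Sa} and~\cite{BGV}. So the sum is the trace of
an endomorphism in $K^b(\MM)$, and it lies in~$Q$. By~\cite{KM}, the
eigenvalues of~$w$ lie in a finite set of algebraic numbers that is independent
of~$\ell$. The same holds for~$u$, hence for~$uw$. So our element of~$Q$ is
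algebraic, and corollary~\ref{algebraic} applies.
\end{proof}

\para{}
For the rest of this section $k$ is an algebraic closure of~$\FF(C)$. Consider
finitely many Chow motives over~$k$. By theorem~8.2 of~\cite{dJ}, after
replacing $C$ by a finite cover, each of them is a summand of a sum of motives
$h(Z_\eta)(d)[2d]$, with $Z\to C$ a semistable family. We make such
replacements without comment. As before, $\Pi$ is the projector onto the
invariants of $\Gal(k/\FF(C))$.

\begin{proposition}\label{pure}
Let $P$ be a Chow motive over~$k$, and let $x,y\in C$.

\textup{(i)} The complex $\Phi_x(P)$ is isomorphic to a complex with zero
differential. So there are objects $V^j_x(P)\in\MM$ with realisation
$\gr^W\HH^j_\ell(P)$.

\textup{(ii)} The operator $N^\dagger$ on $V^j_x(P)$ is motivated.

\textup{(iii)} The map $V^j_x(P)\to V^j_y(P)$ induced by~$\Pi$ is motivated.
\end{proposition}

\begin{proof}
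(i) First suppose that $\HH_\ell(P)=0$ for all~$\ell$. We show that
$\Phi_x(P)=0$. View the coevaluation $\one\to P\otimes P^\vee$ as a collection
of cycles on generic fibres of semistable families~$Z$. Over a small open
$U\subset C$ it factors through a motive with zero realisation. So the closure
of each cycle has class zero on~$Z_U$. By corollary~\ref{vertical}(i), the
corresponding morphism $\one\to h(Z)(d)[2d]$ factors in~$\MM$ through Gysin
maps of fibre components. These become zero in $h(Z_U)$, hence in
$\Psi h(Z_\eta)$. So the coevaluation of $\Phi_x(P)$ vanishes.

In general, let $b_+$ and $b_-$ be the sums of the even and of the odd Betti
numbers of~$P$. They do not depend on~$\ell$, by \cite{KM} applied to a closed
fibre. Let $\mathbb S$ be the Schur functor of the rectangle with $b_++1$ rows
and $b_-+1$ columns. It kills a super vector space of dimension $(b'_+|b'_-)$
exactly when $b'_+\le b_+$ and $b'_-\le b_-$, by 1.9 of~\cite{De02}. By the first paragraph,
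$\mathbb S\Phi_x(P)=0$.

Let $\partial$ be the total differential of a complex representing $\Phi_x(P)$.
Its $\ell$-adic rank~$\rho$ is independent of~$\ell$, since the cohomology has
dimension $b_++b_-$. Fix $\ell\in\{\ell_1,\ell_2\}$. Take the pseudo-abelian
$\QQ_\ell$-linear tensor category spanned by the realisation of~$\MM$, and
divide it by numerical equivalence. As the K\"unneth projectors are present,
the quotient is semisimple and has a super fibre functor~$\omega$; see
\cite{Ja} and 7.1 of~\cite{De90}. This functor preserves traces. The cohomology
of $\omega\Phi_x(P)$ is killed by~$\mathbb S$, so it has dimension at most
$b_++b_-$. Hence $\rk\omega(\partial)\ge\rho$.

By semisimplicity there is a $\QQ_\ell$-linear combination~$g$ of motivated
maps such that $\omega(g\partial)$ is a projector of rank $\rk\omega(\partial)$.
Then $(g\partial)_\ell$ has at least, hence exactly, $\rho$ non-zero
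eigenvalues. This is a Zariski open condition on~$g$, so one motivated~$g$
satisfies it for both $\ell_1$ and~$\ell_2$. By lemma~\ref{fitting},
$\partial$ is split. This proves~(i).

(ii) The operator $N^\dagger$ exists $\ell$-adically by 1.8.4 of~\cite{De80}. We
first show that the projector onto the $\slt$-invariants is motivated. It
suffices to treat $P=h(Z_\eta)$. The weight complex of $h(Z_x)$ is the
Mayer--Vietoris complex. So specialisation gives a motivated map
$\sigma\colon J_x\to V_x(P)$, and it respects the intersection forms. By
proposition~\ref{delta} its image is the space of $\slt$-invariants, and it
kills $\im\delta$. Put $s=\sigma\varpi$, with $\varpi$ as in
corollary~\ref{vertical}. For $v\in J_x$ we have
${}^ts\,\sigma v\equiv v\bmod J_x^\perp$, and $s$ kills~$J_x^\perp$. Hence
$s\,{}^ts$ is the identity on the invariants and zero on their orthogonal
complement, as desired.

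Apply this to $P\otimes P^\vee\otimes P'\otimes P'^\vee$, where $P'$ is the
$h^1$ of an elliptic curve with multiplicative reduction at~$x$. We have
$V_x(P')=\one\oplus\one(-1)$, so $N^\dagger_{P'}$ is motivated. The projection
of $N_P\otimes N^\dagger_{P'}$ to the invariants is a non-zero rational
multiple of the Casimir tensor. Contracting it with~$N_{P'}$ gives a non-zero
rational multiple of~$N^\dagger_P$.

(iii) Again take $P=h(Z_\eta)$, and let
$\mathrm{sp}_x\colon\HH(Z)\to V_x(P)$ be the specialisation map. With $g$ as in
proposition~\ref{fixed}, the required map is
$\mathrm{sp}_y\circ g\circ{}^tg\circ{}^t\mathrm{sp}_x$.
\end{proof}

\begin{proposition}\label{transportp}
Let $M\in\DA_c(\FF(C))$, and let $\gamma$ be a Tate class of~$M$ that is fixed
by $\Gal(k/\FF(C))$. If $\gamma$ is specialisable at one point of~$C$, then it
is specialisable at every point.
\end{proposition}

\begin{proof}
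The argument is a version for complexes of Deligne's canonical splitting of a
relative monodromy filtration. Filter~$M$ with graded pieces $P^i[-i]$, and fix
$x\in C$. By proposition~\ref{pure}(i), the filtered object $\Phi_x(M)$ is
represented by
\[
 V=\bigoplus_{i,j}V^{i,j},\qquad V^{i,j}=V^j_x(P^i),
\]
with a differential $D=\sum_{r\geq1}D_r$ and a chain map
$N=\sum_{r\geq0}N_r$. Here $V^{i,j}$ has degree $i+j$, and the terms of
index~$r$ raise $i$ by~$r$. The map $D_1$ comes from $P^i\to P^{i+1}$, and
$N_0$ is the monodromy of the~$P^i$. By proposition~\ref{pure}(ii), $N_0$ is
part of a motivated $\slt$-triple. The part of weight~$w$ of $V^{i,j}$ has
$\slt$-weight $w-j$. Since $D$ preserves~$w$ and $N$ lowers it by~$2$, the
$\slt$-weights of $D_r$ and $N_r$ are $r-1$ and $r-2$.

We have $\End(V)=\ker(\ad N_0^\dagger)\oplus\im(\ad N_0)$. Conjugate
successively by automorphisms $1+g_r$, where $g_r$ is motivated, preserves
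degree and weight, and raises $i$ by~$r$. This changes $N_r$ by $[g_r,N_0]$. So
we may assume that $N_r$ commutes with $N_0^\dagger$ for all $r\geq1$.

Now $D=D_1$. Indeed, let $r\ge2$ be minimal with $D_r\neq0$. Then
$[N_0,D_r]=[D_1,N_{r-1}]$. The right side commutes with~$N_0^\dagger$, as $D_1$
does, so both sides vanish. But $\ad N_0$ is injective in positive weights, a
contradiction.

The class of~$\gamma$ therefore decomposes as $\sum_r\gamma_r$, with
$\gamma_r\in\HH^r(V^{\bullet,-r})$ of $\slt$-weight~$r$. The local system
$\HH^r(\HH_\ell^{-r}(P^\bullet))$ is pure of weight~$-r$, so it has no Tate
classes for $r\neq0$. Hence $\gamma_r=0$ for $r<0$, and $\gamma_0$ is the value
at~$x$ of the image~$\bar\gamma$ of~$\gamma$ in
$\HH^0(\HH^0_\ell(P^\bullet))$. From $N\gamma=0$ we get $N_0\gamma_0=0$, so
$\gamma_0$ is $\slt$-invariant. If $r>0$ is minimal with $\gamma_r\ne0$, then
$N_0\gamma_r=-N_r\gamma_0$ is killed by~$N_0^\dagger$. So it vanishes, and
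$\gamma_r=0$ after all.

We conclude that $\gamma$ is specialisable at~$x$ if and only if $\bar\gamma$
is represented by a motivated cocycle of the complex $V^0_x(P^\bullet)$. By
proposition~\ref{pure}(iii), $\Pi$ gives a motivated chain map
$V^0_x(P^\bullet)\to V^0_y(P^\bullet)$. It takes $\bar\gamma$ to~$\bar\gamma$,
because $\bar\gamma$ is invariant.
\end{proof}

\section{Deformations of specialisable classes}\label{deform}

\readme
The goal of this section is the following theorem. Its proof is
in~\S\ref{proofmain}, and rests on theorem~\ref{transport}.

\begin{theorem}\label{main}
Let $M$ be a motive over a finitely generated field $K\subset\CC$, and let
$E\subset\End(M)$ be a field, with set of finite places~$\Lambda$.

\textup{(a)} If $(M,E)$ is accessible, then $\HH_\Lambda(M)$ is compatible above
every prime number.

\textup{(b)} In general, $\HH_\Lambda(M)$ is compatible above all but finitely
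many prime numbers.
\end{theorem}

\para{}\label{agv}
We need a result of Ayoub, Gallauer and Vezzani (theorem~3.3.3 of~\cite{AGV},
together with \S2.8, \S3.7 and \S3.8). Let $F/\QQ_p$ be finite, and let $\fS$
be a formal scheme of finite type over~$\mathcal O_F$. There is a functor from
motives on the special fibre to rigid motives on the generic fibre, with right
adjoint~$\chi$. It induces a fully faithful monoidal functor on modules
over~$\chi\one$. Locally for the rig-\'etale topology, every compact rigid
motive lies in its image. If $\fS$ is the completion of a scheme, then $\chi$
agrees with $i^*j_*$ on analytifications.

\begin{lemma}\label{glue}
Let $S$ be a smooth curve over~$F$, and let $M$ be a twist and shift of the
motive of a smooth projective $S$-scheme. Let an affinoid in $S^{\mathrm{an}}$
be given. After enlarging~$F$, it is covered by the images of the rigid generic
fibres of finitely many strictly semistable $\mathcal O_F$-curves~$\fS$, with
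connected special fibre and with \'etale maps $\fS_F\to S$, that have the
following property.

Let $C$ be a component of the geometric special fibre, and let $M_C$ be the
generic stalk of $\Psi M$ on~$C$. Let $s\in\fS(\mathcal O_{\bar F})$ reduce to
$x\in C$. Then there is an isomorphism $\Psi(M_s)\cong\Psi_x(M_C)$ that commutes
with the natural maps from the stalk $(\Psi M)_x$.
\end{lemma}

\begin{proof}
Call a lax monoidal functor~$T$ \emph{adapted} if the coevaluation
$T\one\to T(M\otimes M^\vee)$ lifts to $TM\otimes_{T\one}TM^\vee$. Such a lift
makes $TM$ and $TM^\vee$ dual modules over~$T\one$. If $T\to T'$ is a lax
monoidal transformation, then $T'$ is adapted too. Moreover
$TM\otimes_{T\one}T'\one\to T'M$ is an isomorphism, since a morphism of duality
data is invertible.

By \S\ref{agv} there is a finite rig-\'etale cover by formal models on which
both $M$ and $M^\vee$ come from $\chi\one$-modules. There $\chi$ is adapted, by
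full faithfulness. Algebraise these models, and dominate them by strictly
semistable ones. Then $T=(\Psi-)_x$ receives a transformation from a stalk
of~$\chi$, so it is adapted.

The functors $M\mapsto\Psi(M_s)$ and $M\mapsto\Psi_x(M_C)$ receive
transformations from~$T$, and they send $\one$ to~$\one$. So both take the
value $TM\otimes_{T\one}\one$, for two augmentations of the algebra~$T\one$.
This algebra is $\one$ if $x$ is a smooth point. If $x$ is a node, it is
$\one\oplus\one(-1)[-1]$, the free commutative algebra on $\one(-1)[-1]$. Its
augmentations are then classified by $\FF^\times\otimes\QQ=0$. So the two
augmentations are homotopic.
\end{proof}

\begin{theorem}\label{transport}
Let $f\colon X\to S$ be a smooth projective family over a connected variety
over~$\bar\QQ_p$, and let $\gamma$ be a global section of
$\prod_\ell\mathrm R^{2d}f_*\QQ_\ell(d)$. If $\gamma_s$ is specialisable for
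one $s\in S(\bar\QQ_p)$, then it is specialisable for all~$s$. In particular,
accessible classes are specialisable.
\end{theorem}

\begin{proof}
Joining points by chains of curves, we may assume that $S$ is a smooth
geometrically connected curve over~$F$. Each $\gamma_\ell$ is Galois invariant
over a finite extension, because this holds at one point. Put
$M=h(X/S)(d)[2d]$, and take $\fS$ as in lemma~\ref{glue}.

The section~$\gamma$ gives an invariant Tate class $\gamma_C$ of each~$M_C$. By
degeneration of the Leray spectral sequence it also lifts to a class in
$\HH^0_\ell((\Psi M)_x)$, which maps to $\gamma_s$ and to~$\gamma_C$. By
lemma~\ref{glue}, $\gamma_s$ is specialisable if and only if $\gamma_C$ is
specialisable at~$x$. By proposition~\ref{transportp} the latter condition does
not depend on $x\in C$. A point that reduces to a node links the two components
through that node. As the special fibre is connected, either all or none of the
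$\gamma_s$ with $s\in\fS(\mathcal O_{\bar F})$ are specialisable.

The images of these generic fibres are quasi-compact open subsets that form an
admissible cover of the connected rigid curve~$S^{\mathrm{an}}$. Two of them
that meet have a $\bar\QQ_p$-point in common. This proves the first assertion.
The second follows with lemma~\ref{traces}(i).
\end{proof}

\para{}\label{luzheng}
The last ingredient is the valuative criterion of Lu and Zheng~\cite{LZ}. Let
$\mathcal O$ be the henselisation of $\mathbb Z_{(p)}$, and let $S$ be a variety
over its fraction field. Consider lisse $\lambda$-adic sheaves on~$S$, for
$\lambda\nmid p$. Suppose that at every closed point of~$S$ the traces of Weil
elements lie in~$E$ and are independent of~$\lambda$. Then the same holds at
every point of~$S$ with values in the fraction field of a henselian valuation
ring that dominates~$\mathcal O$ and has finite residue field.

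\para{Proof of theorem~\ref{main}.}\label{proofmain}
We may assume that $M$ is a summand of~$\HH^i(X)$. Spread $X$ out to a smooth
projective family over a smooth $\QQ$-variety~$S$ with function field~$K$.
View each $u\in E$ as a correspondence on~$X$. It extends to a global section
over~$S$. We claim that each connected component of $S_{\bar\QQ_p}$ contains a
point at which all $u\in E$ are specialisable. In case~(a) this is claimed for
all~$p$, and in case~(b) for all but finitely many~$p$. It suffices to consider
a basis of~$E$.

In case~(a), this basis is constructed from finitely many varieties, cycles,
and families over smooth connected curves. All classes that occur are
motivated. So the whole construction is defined over the function field of a
smooth $\QQ$-variety~$S'$ that dominates~$S$, and it spreads out after
shrinking~$S'$. Specialise it at a $\bar\QQ_p$-point of~$S'$ above the given
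component. There the classes~$u$ are accessible, hence specialisable by
theorem~\ref{transport}.

In case~(b), the basis is obtained from algebraic cycles and inverses of
Lefschetz operators on finitely many polarised $K$-varieties. Let $K_0$ be the
algebraic closure of $\QQ$ in~$K$. Spread these data out over a smooth model
of~$K$ that surjects onto $\operatorname{Spec}\mathcal O_{K_0}[1/m]$, for some
$m\ge1$. If $p\nmid m$, each component of $S_{\bar\QQ_p}$ contains an integral
point of this model. There the claim follows from lemma~\ref{traces}(i)
and~(ii).

By theorem~\ref{transport}, all $u\in E$ are specialisable at all points of
$S(\bar\QQ_p)$. This holds for every choice of $\ell_1,\ell_2$
in~\S\ref{most}. Let $F/\QQ_p$ be finite, let $s\in S(F)$, and let $w$ be a
Weil element of~$F$. By lemma~\ref{traces}(iii), the number
\[
 \tr_{\QQ_\ell}\bigl(uw\mid\HH_\ell(M_s)\bigr)=
 \tr_{E\otimes\QQ_\ell/\QQ_\ell}\bigl(u\cdot\tr_{E\otimes\QQ_\ell}(w)\bigr)
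\]
is rational and independent of~$\ell$, for every $u\in E$. The trace form
of~$E$ is non-degenerate. So the trace of~$w$ on $\HH_\lambda(M_s)$ lies in~$E$
and is independent of $\lambda\nmid p$.

Now let $v$ be a valuation of~$K$ with finite residue field of
characteristic~$p$. Its henselisation dominates~$\mathcal O$. By
\S\ref{luzheng}, the traces of all Weil elements at~$v$ lie in~$E$ and are
independent of~$\lambda$. Applying this to the powers of a Weil element gives
the statement for characteristic polynomials. \qed

\begin{corollary}\label{varieties}
Let $X$ be a smooth projective variety over a finite extension~$F$ of~$\QQ_p$.
Assume that a chain of smooth projective families over connected bases joins
$X_{\bar F}$ to a variety that has a smooth projective model, or whose
K\"unneth projectors are algebraic. Then for every~$i$ and every Weil
element~$w$ of~$F$, the characteristic polynomial of~$w$ on $\HH^i_\ell(X)$ has
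rational coefficients and is independent of $\ell\neq p$.
\end{corollary}

\begin{proof}
K\"unneth projectors are global sections in every such family. They are
specialisable at one end of the chain, by lemma~\ref{traces}(i) or~(ii). Apply
theorem~\ref{transport} and lemma~\ref{traces}(iii).
\end{proof}

\begin{thebibliography}{AGV22}\small\setlength{\itemsep}{0pt}
\bibitem[Anc21]{Anc} G. Ancona, Standard conjectures for abelian fourfolds,
 \emph{Invent. Math.} 223 (2021).
\bibitem[An96]{An96} Y. Andr\'e, Pour une th\'eorie inconditionnelle des motifs,
 \emph{Publ. Math. IH\'ES} 83 (1996).
\bibitem[An06]{An06} Y. Andr\'e, D\'eformation et sp\'ecialisation de cycles
 motiv\'es, \emph{J. Inst. Math. Jussieu} 5 (2006).
\bibitem[Ao20]{Ao} K. Aoki, The weight complex functor is symmetric monoidal,
 \emph{Adv. Math.} 368 (2020).
\bibitem[Ay14]{Ay} J. Ayoub, La r\'ealisation \'etale et les op\'erations de
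 Grothendieck, \emph{Ann. Sci. ENS} 47 (2014).
\bibitem[AGV22]{AGV} J. Ayoub, M. Gallauer, A. Vezzani, The six-functor formalism
 for rigid analytic motives, \emph{Forum Math. Sigma} 10 (2022).
\bibitem[BBD82]{BBD} A. Beilinson, J. Bernstein, P. Deligne, Faisceaux pervers,
 \emph{Ast\'erisque} 100 (1982).
\bibitem[BGV23]{BGV} F. Binda, M. Gallauer, A. Vezzani, Motivic monodromy and
 $p$-adic cohomology theories, arXiv:2306.05099.
\bibitem[BGS97]{BGS} S. Bloch, H. Gillet, C. Soul\'e, Algebraic cycles on
 degenerate fibers, in \emph{Arithmetic geometry (Cortona, 1994)}, 1997.
\bibitem[Bo11]{Bo} M. Bondarko, $\mathbb Z[1/p]$-motivic resolution of
 singularities, \emph{Compos. Math.} 147 (2011).
\bibitem[dCM15]{dCM} M. de Cataldo, L. Migliorini, The projectors of the
 decomposition theorem are motivated, \emph{Math. Res. Lett.} 22 (2015).
\bibitem[Co17]{Co} J. Commelin, On compatibility of the $\ell$-adic realisations
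 of an abelian motive, arXiv:1706.09444.
\bibitem[De80]{De80} P. Deligne, La conjecture de Weil II,
 \emph{Publ. Math. IH\'ES} 52 (1980).
\bibitem[De82]{De82} P. Deligne, Hodge cycles on abelian varieties, in
 \emph{Lecture Notes in Math.} 900, 1982.
\bibitem[De90]{De90} P. Deligne, Cat\'egories tannakiennes, in \emph{The
 Grothendieck Festschrift II}, 1990.
\bibitem[De02]{De02} P. Deligne, Cat\'egories tensorielles,
 \emph{Mosc. Math. J.} 2 (2002).
\bibitem[GN90]{GN} F. Guill\'en, V. Navarro Aznar, Sur le th\'eor\`eme local des
 cycles invariants, \emph{Duke Math. J.} 61 (1990).
\bibitem[IZ26]{IZ} K. Ito, H. Zou, Semisimplicity, purity and Mumford--Tate
 conjecture for hyper-K\"ahler varieties, arXiv:2610.07890.
\bibitem[Ja92]{Ja} U. Jannsen, Motives, numerical equivalence, and
 semi-simplicity, \emph{Invent. Math.} 107 (1992).
\bibitem[dJ96]{dJ} A. J. de Jong, Smoothness, semi-stability and alterations,
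 \emph{Publ. Math. IH\'ES} 83 (1996).
\bibitem[KS79]{KS} T. Katsura, T. Shioda, On Fermat varieties,
 \emph{T\^ohoku Math. J.} 31 (1979).
\bibitem[Ka04]{Ka} N. Katz, Larsen's alternative, moments, and the monodromy of
 Lefschetz pencils, in \emph{Contributions to automorphic forms, geometry, and
 number theory}, 2004.
\bibitem[KM74]{KM} N. Katz, W. Messing, Some consequences of the Riemann
 hypothesis for varieties over finite fields, \emph{Invent. Math.} 23 (1974).
\bibitem[KZ25a]{KZa} M. Kisin, R. Zhou, Independence of $\ell$ for Frobenius
 conjugacy classes attached to abelian varieties, \emph{Ann. of Math.} 202 (2025).
\bibitem[KZ25b]{KZb} M. Kisin, R. Zhou, Strongly compatible systems associated to
 semistable abelian varieties, arXiv:2505.02165.
\bibitem[La14]{La} A. Laskar, $\ell$-independence for a system of motivic
 representations, \emph{Manuscripta Math.} 145 (2014).
\bibitem[LZ19]{LZ} Q. Lu, W. Zheng, Compatible systems and ramification,
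 \emph{Compos. Math.} 155 (2019).
\bibitem[Mi22]{Mi22} J. S. Milne, Hodge classes on abelian varieties, notes, 2022.
\bibitem[Mi25]{Mi25} J. S. Milne, Abelian motives and Shimura varieties in nonzero
 characteristic, arXiv:2508.09972.
\bibitem[Mi26]{Mi26} J. S. Milne, On the Hodge, Tate, and standard conjectures for
 abelian varieties, arXiv:2612.32557.
\bibitem[No09]{No} R. Noot, Classe de conjugaison du Frobenius d'une vari\'et\'e
 ab\'elienne sur un corps de nombres, \emph{J. London Math. Soc.} 79 (2009).
\bibitem[Oc99]{Oc} T. Ochiai, $l$-independence of the trace of monodromy,
 \emph{Math. Ann.} 315 (1999).
\bibitem[OAI26]{OAI} OpenAI, Milne's rationality conjecture for abelian varieties,
 preprint, 2026.
\bibitem[RZ82]{RZ} M. Rapoport, Th. Zink, \"Uber die lokale Zetafunktion von
 Shimuravariet\"aten, \emph{Invent. Math.} 68 (1982).
\bibitem[Sa03]{Sa} T. Saito, Weight spectral sequences and independence of $\ell$,
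 \emph{J. Inst. Math. Jussieu} 2 (2003).
\bibitem[Sig26]{Sig} A signature theorem in positive characteristic,
 arXiv:2612.48657.
\end{thebibliography}

\end{document}
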